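\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{ex}[subsection]{Example}

\numberwithin{equation}{section}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Milnor monodromy in rank at least four]
{The first Milnor monodromy of hyperplane arrangements of rank at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

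\subjclass[2020]{Primary 32S22; Secondary 32S55, 14C21, 14J60.}
\keywords{hyperplane arrangement, Milnor fiber, monodromy, pencil, syzygy}

\begin{abstract}
We prove that the monodromy acts trivially on the first cohomology group of the Milnor fiber of any complex hyperplane arrangement of rank at least four, with the exception of the monomial arrangements $\A(n,n,4)$. Hence, in rank at least four, the first Betti number of the Milnor fiber is determined by the intersection lattice. No assumption is made on the multiplicities of the flats.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A:f=0$ be a central arrangement of $d$ distinct hyperplanes in a complex vector space. We assume that $\A$ is essential, so that its rank is the dimension of this space. Let $F:f=1$ be the Milnor fiber and $h:F\to F$ the monodromy, given by the multiplication by $\exp(2\pi i/d)$. We set
\begin{equation}
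\Delta_{\A}(t)=\det\bigl(t\cdot Id-h^*|H^1(F,\C)\bigr).
\end{equation}
The root $1$ of this polynomial has multiplicity $d-1$. A long-standing problem asks whether $\Delta_{\A}(t)$, or just the Betti number $b_1(F)$, depends only on the intersection lattice $L(\A)$, see \cite{D}, \cite{PS2}, \cite{XYZ}.

The answer is positive when the flats of rank two have multiplicity at most three, by the work of S.~Papadima and A.~Suciu \cite{PS2}, see also A.~Libgober \cite{L}. Subarrangements of the classical Coxeter arrangements are treated in \cite{MP}, and reflection arrangements in \cite{MPP}. For arbitrary arrangements of rank at least three, B.~Xie, C.~Yu and Z.~Zheng \cite{XYZ} have recently shown that the roots of $\Delta_{\A}(t)$ have order at most five. Their result does not say which arrangements have a root different from $1$, nor what its multiplicity is.

In rank three there are many such arrangements. In rank four one has the monomial arrangements
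$$\A(n,n,4):\ \prod_{1\le i<j\le 4}(x_i^n-x_j^n)=0,\qquad n\ge 2,$$
whose monodromy comes from the identity
\begin{equation}\label{pluecker}
(x_1^n-x_2^n)(x_3^n-x_4^n)-(x_1^n-x_3^n)(x_2^n-x_4^n)+(x_1^n-x_4^n)(x_2^n-x_3^n)=0,
\end{equation}
see \cite{PY}, \cite{MPP}. The main result of this note says that there is nothing else.

\begin{thm}\label{thmMain}
Let $\A$ be an essential arrangement of $d$ hyperplanes, of rank at least four. If $\A$ is linearly isomorphic to $\A(n,n,4)$ for some $n\ge2$, then
$$\Delta_{\A}(t)=(t-1)^{d-1}(t^2+t+1).$$
In all the other cases one has $\Delta_{\A}(t)=(t-1)^{d-1}$.
\end{thm}

This settles the above problem in every rank except three.

\begin{cor}\label{corMain}
For arrangements of rank at least four, the polynomial $\Delta_{\A}(t)$ and the number $b_1(F)$ are determined by $L(\A)$. One has $b_1(F)=d+1$ if $L(\A)$ is the lattice of some $\A(n,n,4)$ with $n\ge 2$, and $b_1(F)=d-1$ otherwise.
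\end{cor}

Here is an outline of the proof. The results of \cite{XYZ} and an inequality of Hirzebruch type leave only the cubic roots of unity to be considered. Such a root gives a relation
$$f_0g_0^3+f_1g_1^3+f_2g_2^3=0,\qquad f=f_0f_1f_2,$$
of the kind studied in \cite{CL}, \cite{L}. Identities with three terms which are products of linear forms are classified in Section \ref{sec2}, by the method of balanced Hermitian metrics used in \cite{dBP} and, in the form of matrix scaling, in \cite{DSW}.

The main difficulty is that the $g_i$ may have non-linear factors and arbitrarily large degrees. In Section \ref{sec4} we prove by a descent that either there is a relation of degree at most $2d/3$, or the multiplicities of $\A$ satisfy a strong inequality. In the second case $f_0,f_1,f_2$ have a syzygy of degree less than $5d/12$. In both cases an estimate for Hessians, given in Section \ref{sec5}, shows that all the factors involved are linear. The descent is in the spirit of the applications of Bogomolov's inequality by I.~Reider \cite{R}. Gauss maps and Hessians were applied to pencils with completely reducible members by J.~V.~Pereira and S.~Yuzvinsky \cite{PY}, \cite{Yu}.

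\section{Colorings, Hermitian metrics, and monomial arrangements}\label{sec2}

Until subsection \ref{final}, $\A$ denotes an arrangement of $d$ planes in $\PP^3$ without a common point. A \emph{line of $\A$} is the intersection $\ell$ of two of its planes, and $m_\ell$ is the number of planes of $\A$ containing $\ell$. Let $\nu$ be the number of lines with $m_\ell=2$. Counting pairs of planes gives
\begin{equation}\label{pairs}
d^2=d+\sum_\ell m_\ell(m_\ell-1).
\end{equation}

Suppose that the planes are colored. A line is \emph{mixed} if it lies in planes of different colors. The coloring is \emph{admissible} if it is not constant and if, for every color $i$, every mixed line lies in at least two planes whose color is not $i$.

\begin{lem}\label{lemHalf}
Let $\A$ have an admissible coloring and let $x\in\PP^3$. Then at least half of the planes of $\A$ miss $x$. For each color $i$, at least half of the planes whose color is not $i$ miss $x$.
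\end{lem}

\begin{proof}
Let $a$ and $a'$ be the numbers of planes containing and missing $x$, and let $a_i,a_i'$ count those of color $i$. Suppose that a plane $H$ of color $i$ misses $x$. The planes through $x$ of the other colors cut distinct mixed lines on $H$. Each of these lines lies in a second plane whose color is not $i$, and this plane misses $x$. Hence
\begin{equation}\label{half}
a'-a_i'\ge a-a_i
\end{equation}
for all $i$ in the non-empty set $I=\{i:a_i'>0\}$. If $I=\{i\}$, this forces all the planes to have color $i$. So $|I|\ge2$, and the sum of \eqref{half} over $I$ gives $a'\ge a$. Then \eqref{half} holds for $i\notin I$ as well.
\end{proof}

We use the following known fact, see \cite{Ba}, \cite{dBP}. Give positive weights $w_H$, with sum $w$, to finitely many planes in $\PP^3$. Assume that, for $k=1,2,3$, the planes containing any given linear subspace of codimension $k$ have total weight less than $kw/4$. Then there is a \emph{balanced} Hermitian product on the space of linear forms. This means that
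$$\sum_H w_H\,u_Hu_H^*=\frac w4\,Id,$$
where $u_H$ is an equation of $H$ of norm one and $u_Hu_H^*$ is the orthogonal projection on $\C u_H$. Recall also that a Hermitian operator $S\ge0$ of rank at most $k$ satisfies $(\tr S)^2/k\le\tr S^2\le(\tr S)^2$.

The next inequality is a case of the one in \cite{dBP}. We include the short proof.

\begin{lem}\label{lemHirz}
If $\A$ has an admissible coloring, then $m_\ell<d/2$ for all $\ell$, and
\begin{equation}\label{hirz}
2\nu\ge 3d+\sum_{m_\ell\ge4}m_\ell(m_\ell-3).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lemHalf}, a point lies in at most $d/2$ planes. It follows that $m_\ell<d/2$ and $d\ge6$, so there is a balanced product for the weights $w_H=1$. Set $S_\ell=\sum_{H\supset\ell}u_Hu_H^*$, an operator of rank two. Then
$$\frac34d^2=\sum_{H,H'}\bigl(1-|\langle u_H,u_{H'}\rangle|^2\bigr)=\sum_\ell(m_\ell^2-\tr S_\ell^2)\le\frac12\sum_\ell m_\ell^2 .$$
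Now use \eqref{pairs}.
\end{proof}

\begin{prop}\label{propSplit}
Let $P_0,P_1,P_2$ be pairwise coprime products of $\delta$ linear forms on $\C^4$, with $P_0+P_1+P_2=0$. Assume that the corresponding planes have no common point. Then the $P_i$ are reduced and, in suitable coordinates, they are proportional to the three terms of \eqref{pluecker}, with $\delta=2n$ and $n\ge2$.
\end{prop}

\begin{proof}
Give to a factor of $P_i$ the color $i$, and a weight equal to its multiplicity. At a common zero $x$ of the $P_i$, their initial forms are pairwise coprime. Hence the three multiplicities at $x$ have the same value $\mu_x$. Choose one of our planes $H$ missing $x$, say of color $0$. The planes of colors $1$ and $2$ through $x$ cut distinct lines on $H$, and $P_1=-P_2$ on $H$. Thus $2\mu_x\le\delta$.

It follows that the total weight through any point is at most $3\delta/2$, that the total weight through a line is smaller than $3\delta/2$, and that each weight is at most $\delta/2$. So a balanced product exists.

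Let $S_i=\sum w_Hu_Hu_H^*$, the sum being over the planes of color $i$. Since $S_0+S_1+S_2=\frac{3\delta}4Id$, we have
\begin{equation}\label{glob}
\sum_{i<j}(\delta^2-\tr S_iS_j)=\frac{15}8\delta^2+\frac12\sum_i\tr S_i^2\ge\frac94\delta^2.
\end{equation}
For a mixed line $\ell$, let $S_{\ell,i}$ be the part of $S_i$ coming from the planes through $\ell$. These three operators have the same trace $\mu_\ell$, and their sum $S_\ell$ has rank two. Hence
\begin{equation}\label{loc}
\sum_{i<j}(\mu_\ell^2-\tr S_{\ell,i}S_{\ell,j})=3\mu_\ell^2-\frac12\tr S_\ell^2+\frac12\sum_i\tr S_{\ell,i}^2\le\frac94\mu_\ell^2.
\end{equation}
The left-hand sides of \eqref{loc} add up to that of \eqref{glob}, and $\sum\mu_\ell^2=\delta^2$. So equality holds everywhere.

Thus each $S_i$ is scalar, and each mixed line $\ell$ lies in exactly one plane of each color. The $\mu_\ell$-th powers of the equations of these three planes are linearly dependent, so $\mu_\ell=1$. Moreover, $S_\ell$ is $3/2$ times an orthogonal projection. This gives the following property of the unit equations.
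\begin{itemize}
\item[$(*)$] If $u,w$ have different colors, then $|\langle w,u\rangle|=1/2$, and $w-2\langle w,u\rangle u$ defines a plane of the third color.
\end{itemize}

Assume first that the equations of each color are pairwise orthogonal. Then each color is an orthonormal basis. Take color $0$ as the standard basis, scaled so that $\frac12(1,1,1,1)$ has color $1$. By $(*)$, colors $1$ and $2$ consist of the vectors $\frac12(1,\pm1,\pm1,\pm1)$, according to the parity of the signs. These are the three orthogonal frames of the root system $D_4$, which is the case $n=2$.

Otherwise we may assume that color $0$ contains
$$u=(e_1+e_2)/\sqrt2\quad\text{and}\quad v=(e^{i\theta}e_1+e^{-i\theta}e_2)/\sqrt2,$$
with $e_1,e_2$ orthonormal and $0<\theta<\pi/2$. Let $w$ have color $1$ or $2$, scaled so that $\langle w,u\rangle=1/2$. By $(*)$, both $\langle w,v\rangle$ and $\langle w,v\rangle-\cos\theta$ have modulus $1/2$. Hence $\langle w,v\rangle=e^{\pm i\theta}/2$. It follows that $w=(e_j+w')/\sqrt2$, where $j\in\{1,2\}$ and $w'$ is a unit vector orthogonal to $e_1,e_2$. Both values of $j$ occur in both colors, since $S_1,S_2$ are scalar.

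By $(*)$, two such vectors with different colors and different $j$ have proportional $w'$. So the $w'$ span just two lines, and these are orthogonal since $S_1$ is scalar. We obtain an orthonormal basis $e_1,\dots,e_4$ in which the planes of color $1$ have equations $e_j-\zeta e_k$ with $|\zeta|=1$ and $jk\in\{13,24\}$, and those of color $2$ have such equations with $jk\in\{14,23\}$. By $(*)$, the same holds for color $0$, with $jk\in\{12,34\}$.

Let $Z_{jk}=Z_{kj}^{-1}$ be the finite non-empty set of the numbers $\zeta$ which occur. Then $(*)$ gives $Z_{jk}Z_{kl}\subset Z_{jl}$ for distinct $j,k,l$. Rescale the basis so that $1\in Z_{1k}$ for $k=2,3,4$. Then all the $Z_{jk}$ are equal to the group of $n$-th roots of unity, for some $n$. Finally $n\ge2$, as the planes have no common point.
\end{proof}

\section{Jacobian syzygies and quasi-toric relations}\label{sec3}

From now on we assume that $\Delta_\A(t)$ has a root $\lambda\ne1$. Fix a general plane $\Pi\subset\PP^3$. By the Lefschetz theorem, the restriction to $\Pi$ preserves the fundamental group of the complement, and hence the first homology of its cyclic covers. The lines of $\A$ correspond to the multiple points $p$ of the line arrangement $\A\cap\Pi$, and we write $m_p$ for their multiplicities.

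\begin{lem}\label{lemOrder}
The conclusions of Lemma \ref{lemHirz} hold for $\A$, and $\lambda$ has order three.
\end{lem}

\begin{proof}
Let $q$ be the order of $\lambda$. By \cite[Theorems 1.5 and 1.6]{XYZ}, one has $q\le5$ and
\begin{equation}\label{xyz}
d^2\le\sum_{q\mid m_\ell,\ m_\ell\ge3}m_\ell^2.
\end{equation}
In particular, $q$ is a power of a prime $q'$. The modular bound of \cite{PS1}, together with \cite[Lemma 3.1]{PS2}, gives a non-constant map $\A\to\Z/q'$ with the following property. Its values on the planes through $\ell$ have sum zero if $q'\mid m_\ell$, and they are all equal otherwise. This is an admissible coloring, so Lemma \ref{lemHirz} applies.

If $q\ne3$, only lines with $m_\ell\ge4$ occur in \eqref{xyz}. Then \eqref{pairs} gives $d+2\nu\le\sum_{m_\ell\ge4}m_\ell$, which contradicts \eqref{hirz}.
\end{proof}

In particular $3\mid d$. The following lemma is the usual inflection argument, see \cite{P}.

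\begin{lem}\label{lemSyz}
Let $\theta$ be a logarithmic derivation of $\A\cap\Pi$, with coefficients homogeneous of degree $r$, which is not a multiple of the Euler derivation. Then $r\ge d/3$.
\end{lem}

\begin{proof}
Let $x$ be the column of coordinates on $\Pi$. The equation of each line of $\A\cap\Pi$ divides $\det(x,\theta x,\theta^2x)$, a form of degree $3r$. If $3r<d$, this form vanishes. Then all the leaves of the foliation defined by $\theta$ are lines, so they form the pencil of lines through a point $p$. Modulo the Euler derivation we get $\theta=g\,\partial_p$ with $g\ne0$, and the lines of $\A\cap\Pi$ missing $p$ divide $g$. There are more than $d/2$ such lines, a contradiction.
\end{proof}

\begin{definition}
A \emph{relation of degree $\delta$} is a triple of pairwise coprime forms $P_0,P_1,P_2$ of degree $\delta>0$, such that $P_0+P_1+P_2=0$ and $P_0P_1P_2$ is the product of $f$ and a cube. Relations on $\Pi$ are defined in the same way, using $f|_\Pi$.
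\end{definition}

For a relation we have $P_i=f_ig_i^3$ with $f=f_0f_1f_2$. This is a quasi-toric relation of type $(3,3,3)$ in the sense of \cite{CL}.

\begin{prop}\label{propRel}
\begin{enumerate}
\item There is a relation.
\item The common zeros of the forms in a relation lie on the lines of $\A$.
\item Every relation on $\Pi$ is the restriction of a relation of the same degree.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y$ be a smooth projective equivariant model of the triple cover $z^3=f$ of $\PP^3$. The space $H^1(F,\C)_1$ has weight two and $H^1(F,\C)_{\ne1}$ has weight one, see \cite{DP}. Hence $H^1(Y,\C)=H^1(F,\C)_\lambda\oplus H^1(F,\C)_{\overline\lambda}$.

For a reduced plane curve of degree $d$ and for $0<k<d$, the part of $H^{1,0}$ of the Milnor fiber with eigenvalue $\exp(-2\pi ik/d)$ embeds in the space of Jacobian syzygies of degree $k-2$, see \cite[Sections 2 and 3]{DSt}. For $\A\cap\Pi$ and $k=d/3$, this space is zero by Lemma \ref{lemSyz}. So the covering group acts on $H^{1,0}(Y)\ne0$ by a single non-trivial character.

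Put $\omega=\exp(2\pi i/3)$. The lattice of the Albanese variety of $Y$ is then a free $\Z[\omega]$-module, for the multiplication by scalars. So this variety is a power of the elliptic curve $E:z^3=s(s+1)$, and there is a non-constant equivariant map $\varphi:Y\to E$. Write $s\circ\varphi=P_0/P_1$ with coprime forms of degree $\delta$, and set $P_2=-P_0-P_1$. By Kummer theory, $P_0P_1P_2$ has the form $fg^3$ or $f^2g^3$. In the second case, the cross product $\nabla P_0\times\nabla P_1/(fg^2)$, computed on $\Pi$, is a logarithmic derivation of degree $d/3-2$ which kills $P_0$. This contradicts Lemma \ref{lemSyz}, and (1) follows.

Conversely, a relation defines an equivariant map $Y\to E$. A rational map to $E$ is regular at every smooth point, and the cover $z^3=f$ is smooth away from the lines of $\A$. This proves (2).

Let $Y_\Pi$ be a smooth model of the cover of $\Pi$. By the Lefschetz theorem, the covers of the two complements have the same integral mixed Hodge structure on $H_1$. Hence $Y_\Pi$ and $Y$ have the same Albanese variety, and each equivariant map $Y_\Pi\to E$ extends to an equivariant map $Y\to E$. By (2), the relation so obtained acquires no common factor on $\Pi$. This proves (3).
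\end{proof}

\subsection{The coloring given by a minimal relation}\label{setup}
We fix a relation $P_i=f_ig_i^3$ of \emph{minimal} degree $\delta$. The planes dividing $f_i$ receive the color $i$, and we set $d_i=\deg f_i$. At least two colors occur. Indeed, if $f_1=f_2=1$, the three forms $\omega^j(g_1+\omega^jg_2)$ give a relation of degree $\delta/3$. Let $m_{p,i}$ be the number of lines of color $i$ through a multiple point $p\in\Pi$.

If $3\nmid m_p$, all the exceptional curves of $Y_\Pi$ over $p$ are rational, and the map to $E$ contracts them. So $p$ is not a base point of the pencil spanned by the $P_i$. In particular, $p$ is not mixed.

Let $X\to\Pi$ be the blow-up of the multiple points with $3\mid m_p$, with exceptional curves $E_p$, and let $H$ now denote the class of a line. The normalized triple cover of $X$ is smooth near each $E_p$. Hence the pencil gives a morphism $X\to\PP^1$. Write its fiber class, and the class of the strict transform of $\A\cap\Pi$, as
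$$T=\delta H-\sum\delta_pE_p,\qquad D=dH-\sum m_pE_p.$$
Since $D$ is contained in fibers, we have
\begin{equation}\label{TD}
T^2=T\cdot D=0,\qquad D^2\le0,
\end{equation}
the last claim by the Hodge index theorem. If $\delta_p>0$, each $P_i$ has multiplicity $\delta_p$ at $p$. If $\delta_p=0$, the point $p$ is not mixed. In both cases
\begin{equation}\label{cong}
m_{p,0}\equiv m_{p,1}\equiv m_{p,2}\equiv\delta_p\pmod3.
\end{equation}
In particular, the coloring is admissible.

Let $N$ be the number of mixed triple points and $N'$ the number of the other triple points. Let $B$ be the set of points with $3\mid m_p$ and $m_p\ge6$, and put $b=\sum_{p\in B}m_p^2$. Counting pairs of lines of different colors, we get, for any numbering of the colors,
\begin{equation}\label{cross}
d_0(d_1+d_2)\le2N+\frac b4,\qquad N\le d_1d_2\le\frac{(d_1+d_2)^2}4.
\end{equation}

\section{A descent on the Fermat cubic}\label{sec4}

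For a vector bundle $V$ of rank three on a smooth projective surface, put $\Theta(V)=c_1(V)^2/6-\ch_2(V)$. Bogomolov's theorem says that, if $\Theta(V)<0$, then $V$ is slope unstable with respect to every nef and big class, see \cite[Theorem 7.3.3]{HL}.

\begin{prop}\label{propDescent}
If $-D^2<3N$, then $\delta<d$.
\end{prop}

\begin{proof}
By \eqref{TD} we have $N>0$, so the three colors occur. By Proposition \ref{propRel}(3), it is enough to find a relation on $\Pi$ of degree less than $d$.

\medskip\noindent\emph{Step 1. A vector bundle.}
Let $\pi:X'\to X$ be the minimal resolution of the cover obtained by extracting the cube roots of $P_1/P_0$ and $P_2/P_0$. Its Galois group is $G=(\Z/3)^2$. The cube roots of the $P_i$ define a morphism
$$x=(x_0:x_1:x_2):X'\to\Gamma,\qquad\Gamma:\ x_0^3+x_1^3+x_2^3=0,$$
which is equivariant for a diagonal action of $G$ on $\C^3$.

On $X$, the fiber $P_i=0$ is the part of $D$ of color $i$ plus three times a divisor. Hence $\pi^*D=3Z$ for an effective divisor $Z$, and $Z^2=D^2$. Each connected component of $Z$ is sent by $x$ to a flex of $\Gamma$. Choose a basis $e_0,e_1,e_2$ of $\C^3$ such that $e_0$ spans this flex and $e_0,e_1$ span its tangent line. Define $V\subset\OO_{X'}^3$ to be
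$$\OO e_0\oplus\OO(-Z)e_1\oplus\OO(-2Z)e_2$$
near this component, and $\OO^3$ away from $Z$. The bundle $V$ is $G$-invariant, and $\OO^3/V\simeq\OO_Z\oplus\OO_{2Z}$. Therefore
$$c_1(V)=-3Z,\qquad\ch_2(V)=\tfrac52Z^2,\qquad\Theta(V)=-D^2.$$

\medskip\noindent\emph{Step 2. The bundle $V$ is unstable.}
Let $p$ be a mixed triple point and $E'=\pi^*E_p$. This curve is the $G$-cover of $E_p$ branched at three points, so it is isomorphic to $\Gamma$. It has self-intersection $-9$ and meets $Z$ transversally in its nine flexes.

Identify $E'$ and $\Gamma$ with $\C/\Z[\omega]$, the flexes being the $3$-torsion points. Then $x|_{E'}$ has the form $z\mapsto\xi z+z_0$, where $\xi\in\Z[\omega]$ has norm $\delta_p$. By \eqref{cong}, $\xi$ is prime to $3$. The six invertible classes in $\Z[\omega]/3$ are represented by the six units of $\Z[\omega]$. Replacing $\xi$ by the unit congruent to it, we get an \emph{isomorphism} $\psi:E'\to\Gamma$ which agrees with $x$ on $E'\cap Z$.

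At each of these nine points, the coordinates of $\psi$ in the basis $e_0,e_1,e_2$ vanish to the orders $0,1,3$. Hence $\psi^*\OO(-1)$ is a subbundle of $V|_{E'}$. It has degree $-3$, while $V|_{E'}$ has degree $-27$. Let $Q_p$ be the quotient. As a sheaf on $X'$, it has $c_1=2E'$ and $\ch_2=-24-(E')^2=-15$.

Let $V'$ be the kernel of $V\to\bigoplus Q_p$, the sum being over all the mixed triple points. Then
$$c_1(V')^2=9Z^2+72N,\qquad\ch_2(V')=\tfrac52Z^2+15N,$$
and so $\Theta(V')=-D^2-3N<0$.

For a divisor $K$ on $X'$, put $\deg K=\frac19K\cdot\pi^*H$. The curves $E'$ have degree zero. Hence $V$ is unstable for this degree, because $V'$ is. The slope of $V$ is $-\deg Z=-d/3$. Let $W\subset V$ be the largest subsheaf of maximal slope. It is $G$-invariant and has rank one or two.

In the next two steps, $K$ runs over the components of $Z$ of positive degree. Each of them lies over a line of $\A\cap\Pi$ and has multiplicity one in $Z$. The order along $K$ of a non-zero $G$-invariant function is divisible by three.

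\medskip\noindent\emph{Step 3. The case of rank one.}
The generic fiber of $W$ is a point $v=(v_0:v_1:v_2)$. Here the $v_i$ are sections of a line bundle of some degree $s$, without a common divisorial zero. Let $Z^\flat$ be the sum of those $K$ at whose generic point $v$ lies in $V$. Then
$$-\deg Z<\deg W\le-s-\deg(Z-Z^\flat),$$
and so $s<\deg Z^\flat\le d/3$.

Along $K\subset Z^\flat$ the point $v$ reduces to a flex, so $\Phi(v)=v_0^3+v_1^3+v_2^3$ vanishes there. The ratios $v_i^3/v_j^3$ are invariant, so the vanishing order is at least three. But $\Phi(v)$ is a section of a line bundle of degree $3s<3\deg Z^\flat$. Hence $\Phi(v)=0$. Thus $x'=v$ is an equivariant map $X'\to\Gamma$ with $\deg x'^*\OO(1)<d/3$.

\medskip\noindent\emph{Step 4. The case of rank two.}
The generic fiber of $W$ is the kernel of a linear form $v$. Its coefficients $v_0,v_1,v_2$ are again sections of a line bundle of some degree $s$, without a common divisorial zero. The restriction of $v$ to $V$ vanishes along $K$ to an order $z_K\in\{0,1,2\}$, and
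$$s-\sum z_K\deg K=\deg(V/W)<-\deg Z.$$
So $s<\deg Z^\flat\le d/3$, where $Z^\flat$ is now the sum of those $K$ with $z_K=2$.

Let $K\subset Z^\flat$ lie over a line of color $0$, say. Along $K$ the form $v$ reduces to the tangent at a flex with $x_0=0$. Thus $v_1$ is a unit, while $v_0$ and $v_1^3-v_2^3$ vanish. By invariance, $v_1^3-v_2^3$ has order at least three. The function $v_0x_0/(v_1x_1)$ is invariant too, and the order of $x_0/x_1$ is congruent to $1$ modulo $3$. So $v_0$ has order at least two. The dual curve of $\Gamma$ has the symmetric equation
$$\Psi(v)=(v_1^3-v_2^3)^2+v_0^3(v_0^3-2v_1^3-2v_2^3)=0.$$
We see that $\Psi(v)$ vanishes on $6Z^\flat$, and hence $\Psi(v)=0$.

So $v$ is the tangent to $\Gamma$ at a unique point $x'$. This point is again an equivariant map $X'\to\Gamma$. The coefficients of $v$ are the squares of the coordinates of $x'$, so $\deg x'^*\OO(1)=s/2<d/3$.

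\medskip\noindent\emph{Step 5. The new relation.}
In both cases, equivariance gives $x'=(x_0h_0:x_1h_1:x_2h_2)$ with $h_i\in\C(\Pi)$, and $\sum P_ih_i^3=0$. No $h_i$ is zero, since no ratio $P_j/P_k$ with $j\ne k$ is a cube. Clear the denominators. The greatest common divisor of the three terms is a cube, since the smallest of their orders along a curve is attained twice and the $f_i$ are pairwise coprime. Dividing by it, we get a relation on $\Pi$ of degree $3\deg x'^*\OO(1)<d$.
\end{proof}

\begin{cor}\label{corAlt}
If $\delta>2d/3$, then
\begin{equation}\label{strong}
d^2\ge6N+\sum_{p\in B}\Bigl(\frac{47}{12}m_p^2-12m_p\Bigr)\ge6N+\frac{23}{12}\,b.
\end{equation}
\end{cor}

\begin{proof}
We first show that
\begin{equation}\label{D2}
-D^2\ge3N-\frac b{24}.
\end{equation}
For $\delta\ge d$ this follows from Proposition \ref{propDescent}. For $2d/3<\delta<d$, we use $(T-\frac23D)(T-D)=\frac23D^2$, a consequence of \eqref{TD}. It gives
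$$\frac23D^2+\sum_{3\mid m_p}\Bigl(\delta_p-\frac23m_p\Bigr)(\delta_p-m_p)=\Bigl(\delta-\frac23d\Bigr)(\delta-d)<0.$$
By \eqref{cong}, a mixed triple point contributes at least $2$ to the sum, and any other triple point at least $0$. A point of $B$ contributes at least $-m_p^2/36$. This proves \eqref{D2}.

On the other hand, \eqref{pairs} gives $-D^2\le3N+3N'+\sum_Bm_p-2\nu$. Together with \eqref{D2}, this yields $6N'\ge4\nu-2\sum_Bm_p-b/12$. Using \eqref{pairs} again, we get
\begin{align*}
d^2&\ge2\nu+6N+6N'+\sum_Bm_p(m_p-1)\\
&\ge6N+6\nu+\sum_Bm_p(m_p-3)-\frac b{12}.
\end{align*}
Now \eqref{hirz} gives the first inequality in \eqref{strong}. The second one holds because $m_p\ge6$ on $B$.
\end{proof}

\section{Non-linear components in a pencil of surfaces}\label{sec5}

Let $C:q=0$ be an irreducible surface in $\PP^3$ of degree $c\ge2$. Recall that $q$ divides its Hessian determinant $\Hess(q)$ exactly when $C$ is \emph{developable}, that is, a cone or the tangent surface of a space curve.

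\begin{lem}\label{lemDev}
If $C$ is developable, there is a point $x\in\PP^3$ such that a general ruling of $C$ does not meet the lines of $\A$ outside $x$.
\end{lem}

\begin{proof}
For a cone, take the vertex. For a tangent surface any point will do, since a curve whose tangents all meet a fixed line is a plane curve.
\end{proof}

Assume now that $C$ is not developable. Cut it by a plane which is general with respect to all the forms under consideration. For a branch $\beta$ of this section and a form $g$ prime to $q$, let $v_\beta(g)$ be the order of $g$ on $\beta$. By B\'ezout's theorem, $\sum_\beta v_\beta(g)=c\deg g$. We put $h_\beta=\frac12v_\beta(\Hess(q))$, so that
\begin{equation}\label{hsum}
\sum_\beta h_\beta=2c(c-2)<2c^2.
\end{equation}
Set $\epsilon_\beta=1$ if $C$ is smooth at the center of $\beta$, and $\epsilon_\beta=0$ otherwise.

\begin{prop}\label{propHess}
Let $R_0,R_1,R_2$ be pairwise coprime forms on $\C^4$ with sum zero. Let $q_i$ be the product of the distinct non-linear irreducible factors of $R_i$. Let $q$ be an irreducible factor of $q_2$ such that $C:q=0$ is not developable. Then, for every branch $\beta$,
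$$v_\beta(R_1)-v_\beta(q_0q_1q_2/q)\le h_\beta+\epsilon_\beta.$$
\end{prop}

\begin{proof}
Let $k$ be the left-hand side. We may assume that $k>0$. Then $v_\beta$ is given, on the forms involved, by the order along a prime divisor $\Sigma$ of the normalization of $C$. Let $\Xi\subset\C^4$ be the common kernel of the linear factors of $R_0R_1R_2$ which vanish on $\Sigma$. Either $\dim\Xi\ge3$, or the image of $\Sigma$ is the line $\PP(\Xi)$.

For $\xi\in\Xi$ consider the Wronskian
$$W=R_0\partial_\xi R_1-R_1\partial_\xi R_0=R_2\partial_\xi R_0-R_0\partial_\xi R_2.$$
In the local ring of $\PP^3$ along the image of $\Sigma$, the form $R_i/q_i$ divides both $R_i$ and $\partial_\xi R_i$. Hence $R_0R_1R_2/(q_0q_1q_2)$ divides $W$ in this ring. Write $R_2=q^\kappa R$ with $R$ prime to $q$. Then $W/q^{\kappa-1}\equiv-\kappa R_0R\,\partial_\xi q$ modulo $q$. It follows that $\partial_\xi q$ has order at least $k$ along $\Sigma$.

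Parametrize the normalization near a general point of $\Sigma$ by $\mathbf x(\tau,s)\in\C^4$, where $\Sigma$ is $\tau=0$ and $s$ is a general affine coordinate. Put $\mathbf y=\nabla q(\mathbf x)$. Let $\gamma$ be the multiplicity of $\beta$, and $j$ the order of $\mathbf y$ in $\tau$. If $\epsilon_\beta=1$, then $\gamma=1$ and $j=0$. Otherwise $j\ge\gamma$. In both cases $j-\gamma\ge-\epsilon_\beta$.

The cross product of $\mathbf x,\mathbf x_\tau,\mathbf x_s$ has order $\gamma-1$ and is proportional to $\mathbf y$. So it equals $\rho\,\mathbf y$, where $\rho$ has order $\gamma-1-j$. The Hessian matrix of $q$ sends these three vectors to $(c-1)\mathbf y,\mathbf y_\tau,\mathbf y_s$. Applying its adjugate to $\rho\,\mathbf y$, we find
\begin{equation}\label{adj}
(c-1)^2\ \mathbf y\times\mathbf y_\tau\times\mathbf y_s=\rho\,\Hess(q)\,\mathbf x.
\end{equation}

Choose linear coordinates such that the first one has order at most $\gamma$ along $\Sigma$, and the last two basis vectors lie in $\Xi$. If $\dim\Xi=2$, take as first coordinate a general form vanishing on $\Xi$. If $\dim\Xi\ge3$, choose three basis vectors in $\Xi$, and put first a coordinate which does not vanish on $\Sigma$.

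The last two coordinates of $\mathbf y$ then have order at least $k$. So the first coordinate of the left-hand side of \eqref{adj} has order at least $2k+j-1$. Therefore
$$2h_\beta\ge(2k+j-1)-(\gamma-1-j)-\gamma=2(k+j-\gamma)\ge2(k-\epsilon_\beta).\qedhere$$
\end{proof}

\section{The case of plane arrangements in $\PP^3$}\label{sec6}

We keep the notation of subsection \ref{setup}, and distinguish two cases according to the minimal degree $\delta$.

\begin{prop}\label{propSmall}
If $\delta\le2d/3$, then $\A$ is isomorphic to some $\A(n,n,4)$.
\end{prop}

\begin{proof}
Let $q_i$ be the product of the distinct non-linear irreducible factors of $P_i$. Put $c_i=\deg q_i$ and $\bar c=c_0+c_1+c_2$, and note that $3c_i\le\delta-d_i$. By Proposition \ref{propSplit}, it is enough to show that $\bar c=0$.

Let $C:q=0$ be a component of $q_2=0$, of degree $c$. Suppose that $C$ is developable. The zeros of $P_0P_1$ on a general ruling are base points of the pencil. By Proposition \ref{propRel}(2) and Lemma \ref{lemDev}, all the planes of colors $0$ and $1$ then pass through one point. This contradicts Lemma \ref{lemHalf}.

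So Proposition \ref{propHess} applies to $R_i=P_i$. If $v_\beta(P_1)>0$, the center of $\beta$ is a base point. There $P_1$ has the same multiplicity as $P_2$, which is at least three. Hence $v_\beta(P_1)-1\ge\frac23v_\beta(P_1)$. Summing over these branches and using \eqref{hsum}, we get $\frac23c\delta-c(\bar c-c)<2c^2$. By symmetry,
\begin{equation}\label{ci}
\tfrac23\delta<\bar c+c_i\quad\text{whenever }c_i>0.
\end{equation}

If exactly one $c_i$ is positive, \eqref{ci} contradicts $3c_i\le\delta$. If all three are positive, it gives $\delta/2<\bar c\le\delta-d/3$, which contradicts $\delta\le2d/3$.

Suppose finally that $c_0=0$ and $c_1,c_2>0$. Then $\frac43\delta<3\bar c\le2\delta-d_1-d_2$. Since also $d_0\le\delta$, the number $u=(d_1+d_2)/d$ lies in $[\frac13,\frac49]$. On the other hand, \eqref{pairs} and \eqref{hirz} give
$$d^2\ge6N+\sum_B(2m_p^2-4m_p)\ge6N+\tfrac43b.$$
Together with \eqref{cross}, this implies $u(1-u)\le\frac3{16}+\frac7{32}u^2$, that is, $39u^2-32u+6\ge0$. But this convex function is negative at $\frac13$ and at $\frac49$, a contradiction.
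\end{proof}

\begin{prop}\label{propLarge}
The case $\delta>2d/3$ does not occur.
\end{prop}

\begin{proof}
Assume that $\delta>2d/3$, so that \eqref{strong} holds.

\medskip\noindent\emph{Step 1. Each $d_i$ is at most $2d/5$.}
Put $u=(d_1+d_2)/d>0$. From \eqref{cross} and \eqref{strong} we get $23u(1-u)\le3+7u^2$, that is, $(6u-1)(5u-3)\ge0$. We have to exclude $u\le1/6$.

At a mixed point put $m_p'=m_{p,1}+m_{p,2}\ge2$. Summing over the mixed points, we have
$$\sum m_{p,0}m_p'=d_0\,ud,\qquad\sum (m_p')^2\le2\sum m_p'(m_p'-1)\le2(ud)^2.$$
The Cauchy--Schwarz inequality gives $\sum m_{p,0}^2\ge d_0^2/2$. Now $m_{p,0}\le m_p-2$, and $3(m_p-2)^2$ is at most the contribution of $p$ to the middle term of \eqref{strong}. Thus $d^2\ge\frac32d_0^2$, which is false for $d_0\ge5d/6$.

\medskip\noindent\emph{Step 2. A syzygy of small degree.}
Let $\mathcal S$ be the kernel of the map $\bigoplus\OO_{\PP^3}(-d_i)\to\OO_{\PP^3}$ given by $f_0,f_1,f_2$. It is a reflexive sheaf of rank two with first Chern class $-d$. We compute $c_2(\mathcal S)$ on $\Pi$.

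Put $\sigma=\sum_{i<j}d_id_j$ and $\sigma_p=\sum_{i<j}m_{p,i}m_{p,j}$, so that $\sigma=\sum\sigma_p$. At a mixed point $p$, let $f_{i,p}$ be the initial form of $f_i$, and $l_p$ the colength of the local ideal $(f_0,f_1,f_2)$. Then $c_2(\mathcal S)=\sum(\sigma_p-l_p)$.

The syzygies of the binary forms $f_{i,p}$ form a free module with two generators, whose total degrees have sum $m_p$. The Hilbert series shows that $\sigma_p-l_p$ is the product of these two degrees. Hence $\sigma_p-l_p=2$ at a mixed triple point, and in general
$$\sigma_p-l_p\le\min(\sigma_p,m_p^2/4).$$
Let $y$ be the number of points of $B$ where the $m_{p,i}$ are $m_p-2,1,1$ in some order. At these points $l_p=1$ and $\sigma_p=2m_p-3\le m_p^2/4$, so the last bound can be improved by one. Therefore
$$c_2(\mathcal S)+y=2N+Q,\quad\text{where}\quad3N+Q\le\sigma\quad\text{and}\quad Q\le b/4.$$
By \eqref{strong}, $6N+\frac{23}3Q\le d^2$. Multiply this by $\frac1{17}$ and add $\frac{28}{51}$ times the inequality $3N+Q\le\sigma$. We get $2N+Q\le(28\sigma+3d^2)/51$, and so
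$$d^2-4c_2(\mathcal S)\ge\frac{39d^2-112\sigma}{51}+4y.$$
Since $\sigma\le d^2/3$, the right-hand side is at least $\frac5{153}d^2>\frac1{36}d^2$.

By Bogomolov's inequality \cite[Theorem 7.3.1]{HL}, a semistable sheaf of rank two on $\PP^3$ has $c_1^2\le4c_2$. So $\mathcal S$ is unstable, and a non-zero syzygy
\begin{equation}\label{syz}
a_0f_0+a_1f_1+a_2f_2=0
\end{equation}
of minimal total degree $r$ has $r<d/2$. The $a_i$ have no common factor. Hence the corresponding section of $\mathcal S(r)$ has isolated zeros on a general plane, and their number is $c_2(\mathcal S)-r(d-r)\ge0$. It follows that
\begin{equation}\label{gap}
(d-2r)^2\ge\frac{39d^2-112\sigma}{51}+4y,\qquad r<\frac5{12}d.
\end{equation}
No $a_i$ is zero, since otherwise $r\ge d-d_i\ge3d/5$. Put $k_i=\deg a_i=r-d_i\ge0$.

Let $\Lambda$ be the greatest common divisor of the three terms in \eqref{syz}. It is a product of $e$ distinct linear factors of $f$, each of which divides two of the $a_i$. In particular $2e\le3r-d<d/4$. The forms $R_i=a_if_i/\Lambda$ are pairwise coprime, with sum zero.

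\medskip\noindent\emph{Step 3. The $a_i$ are products of linear forms.}
Suppose that $a_2=q^\kappa a$, where $q$ is irreducible of degree $c\ge2$, $\kappa\ge1$, and $a$ is prime to $q$. On $C:q=0$ we have $a_0f_0=-a_1f_1\ne0$.

Suppose that $C$ is developable, and let $x$ be as in Lemma \ref{lemDev}. On a general ruling, the zeros of $f_0$ outside $x$ are zeros of $a_1$, counted with multiplicities, and those of $f_1$ are zeros of $a_0$. Lemma \ref{lemHalf} then gives $k_0+k_1\ge(d_0+d_1)/2$. Hence $2r\ge\frac32(d-d_2)\ge\frac32(d-r)$, that is, $r\ge3d/7$. This contradicts \eqref{gap}.

So Proposition \ref{propHess} applies to the $R_i$. For a branch $\beta$ put
$$r_\beta=v_\beta(f_1)-v_\beta(a_0)=v_\beta(f_0)-v_\beta(a_1).$$
Since $\Lambda q_0q_1$ divides $a_0a_1$ and $q_2/q$ divides $a$, the proposition gives
\begin{equation}\label{rb}
r_\beta\le h_\beta+v_\beta(a)+\epsilon_\beta.
\end{equation}
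Call $\beta$ \emph{special} if $r_\beta>0$, $\epsilon_\beta=1$, $v_\beta(a)=0$ and $v_\beta(a_0a_1)\le1$. The other branches satisfy $r_\beta\le h_\beta+2v_\beta(a)+\frac12v_\beta(a_0a_1)$. Let $M$ be the number of special branches. Summing over all the branches, we get
\begin{equation}\label{sumrb}
c(d_1-k_0)\le2c^2+2c(k_2-\kappa c)+\tfrac12c(k_0+k_1)+M.
\end{equation}

We now bound $M$. The center $p$ of a special branch lies on $f_0=f_1=0$, so it is mixed. By symmetry we may assume that $a_0(p)\ne0$. Up to constants, the initial forms at $p$ of the three terms of \eqref{syz} are
$$f_{0,p},\qquad f_{1,p}\,\alpha,\qquad f_{2,p}\,L^\kappa,$$
where $\deg\alpha\le1$ and $L=0$ is the tangent line of $\beta$. The first two are not proportional. Hence $m_{p,0}\ge m_{p,2}+\kappa$, and \eqref{cong} gives $m_{p,0}\ge m_{p,2}+3$. Thus $r_\beta\ge m_{p,0}-1\ge2$, and $h_\beta\ge1$ by \eqref{rb}. So $M\le2c^2$, by \eqref{hsum}.

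If $\kappa=1$, the third initial form has smaller degree than the first one, so it is proportional to the second one. In view of \eqref{cong}, this forces $m_{p,1}=m_{p,2}=1$ and $m_{p,0}\ge4$. Then $h_\beta\ge2$, and $p$ corresponds to one of the $y$ points of Step 2. So in this case $M\le\min(c^2,y)\le c\sqrt y$.

For every $\kappa$, it now follows from \eqref{sumrb} that $d_1-k_0\le2k_2+\frac12(k_0+k_1)+\sqrt y$. With $w=d_0+d_1$, this reads $2(d-2r)\le w/2+\sqrt y$. As $w\sqrt y\le w^2/60+15y$, we obtain
$$(d-2r)^2\le\frac{w^2}{15}+4y.$$
On the other hand, $\sigma\le wd-\frac34w^2$, and so
$$\frac{39d^2-112\sigma}{51}\ge\frac{39d^2-112wd+84w^2}{51}\ge\frac{140}{39\cdot51}w^2>\frac{w^2}{15}.$$
This contradicts \eqref{gap}, and the claim is proved.

\medskip\noindent\emph{Step 4. The arrangement is monomial.}
Let $\A'\subset\A$ consist of the planes not dividing $\Lambda$. There are more than $d/2$ of them, so they have no common point, by Lemma \ref{lemHalf}. Thus Proposition \ref{propSplit} applies to the $R_i$. They define an arrangement $\B=\A(n,n,4)$ with $2n=r-e$, colored by the three terms of \eqref{pluecker}. It contains $\A'$, with the same colors.

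Let $K\in\B$, say of color $2$. It contains $2n$ mixed lines of $\B$, and any other plane contains at most one of these. The number of planes in $(\A\cup\B)\setminus\A'$ is at most
$$e+3(r-e)-(d-e)=3r-d-e<2n.$$
So one of these lines lies in one plane of $\A'$ of color $0$, in one of color $1$, and in no other plane of $\A\setminus\{K\}$. By \eqref{cong}, and since double lines are not mixed, $K$ belongs to $\A$ and has color $2$ there. Hence $\B\subset\A$, with the same colors.

Put $s=d-6n$, a multiple of three. We have $s\le e$ and $2n+e=r<\frac5{12}(6n+s)$, so $s<6n/7$. Suppose that $s>0$, so that $n\ge4$. Let $K\in\A\setminus\B$, say of color $0$.

We claim that $K$ contains at most two mixed lines of $\B$. Such a line has equations $x_i=\zeta x_j=\zeta'x_k$, where $\zeta,\zeta'$ are $n$-th roots of unity. If $K$ contains it, the equation of $K$ involves exactly the three variables $x_i,x_j,x_k$, as $K\notin\B$. So $\{i,j,k\}$ is determined by $K$. There are then at most two choices for $(\zeta,\zeta')$, since two circles with different centers meet in at most two points.

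The planes of $\B$ of color $1$ form two pencils with disjoint axes, so they cut at least $n$ lines on $K$. The same holds for color $2$. We get at least $2n-4$ distinct lines in $K$ which are mixed for $\A$ but not for $\B$. By admissibility, each of them lies in another plane of $\A\setminus\B$. Hence $s\ge2n-3>6n/7$, a contradiction.

Thus $\A=\B$. But then \eqref{pluecker} is a relation of degree $d/3$, which contradicts $\delta>2d/3$.
\end{proof}

\subsection{Proof of Theorem \ref{thmMain} and of Corollary \ref{corMain}}\label{final}
Let $\A$ have rank at least four, and suppose that $\Delta_\A(t)$ has a root different from $1$. The section of $\A$ by a general subspace of dimension four has the same polynomial $\Delta_\A(t)$, and the same flats of rank at most three. By Propositions \ref{propSmall} and \ref{propLarge}, this section is some $\A(n,n,4)$.

Take the four hyperplanes of $\A$ which correspond to $x_1-x_2$, $x_1-\zeta x_2$, $x_1-x_3$ and $x_1-x_4$, where $\zeta\ne1$ is an $n$-th root of unity. Use successively the flats of rank three given by $x_1=x_2=x_3=0$, by $x_1=x_2=x_4=0$ and by $x_1=x_3=x_4=0$. They show that the equations of these four hyperplanes span all the others. So $\A$ has rank four, and $\A\simeq\A(n,n,4)$.

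For $\A(n,n,4)$, the primitive cubic roots of unity are simple roots of $\Delta_\A(t)$, see \cite{MPP}. By Lemma \ref{lemOrder} there is no other root different from $1$. This proves Theorem \ref{thmMain}.

An arrangement with the same lattice as $\A(n,n,4)$ carries a $3$-net, namely the coloring given by \eqref{pluecker}. A $3$-net makes the primitive cubic roots of unity roots of $\Delta_\A(t)$, see \cite{DP}. So Corollary \ref{corMain} follows from Theorem \ref{thmMain}. \qed

\section{Further examples and remarks}

\begin{ex}
Relations with non-linear factors do exist in rank four. Let $P_0,P_1,P_2$ be the three terms of \eqref{pluecker}, with their signs. Then
$$P_0(P_1-P_2)^3+P_1(P_2-P_0)^3+P_2(P_0-P_1)^3=0$$
is a relation of degree $4d/3$. So a bound on the degree is needed in order to exclude such factors. For $n=2$, the surface $P_0=P_1$ is a desmic quartic, which contains the $16$ mixed lines. Proposition \ref{propHess} gives $h_\beta\ge1$ on each of them, while $\sum h_\beta=16$. Hence that proposition is sharp.
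\end{ex}

\begin{rk}
The results of Sections \ref{sec2} and \ref{sec5} use the dimension of $\PP^3$ in an essential way, and the problem of combinatorial invariance remains open in rank three. Papadima and Suciu \cite[Conjecture 1.9]{PS2} also proposed a formula for the multiplicities of the roots in terms of Aomoto--Betti numbers modulo $2$ and $3$. It fails modulo $2$ in rank three, see \cite{Yo}. Our proof starts from a class in characteristic zero, so it does not compute these modular invariants, nor the torsion in $H_1(F,\Z)$.
\end{rk}

\begin{thebibliography}{99}

\bibitem{Ba} F. Barthe, On a reverse form of the Brascamp--Lieb inequality, Invent. Math. 134 (1998), 335--361.

\bibitem{dBP} M. de Borbon, D. Panov, The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections, arXiv:2601.15430.

\bibitem{CL} J. I. Cogolludo-Agust\'in, A. Libgober, Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves, J. Reine Angew. Math. 697 (2014), 15--55.

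\bibitem{D} A. Dimca, Hyperplane Arrangements: An Introduction, Universitext, Springer, 2017.

\bibitem{DP} A. Dimca, S. Papadima, Finite Galois covers, cohomology jump loci, formality properties, and multinets, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 10 (2011), 253--268.

\bibitem{DSt} A. Dimca, G. Sticlaru, A computational approach to Milnor fiber cohomology, Forum Math. 29 (2017), 831--846.

\bibitem{DSW} Z. Dvir, S. Saraf, A. Wigderson, Improved rank bounds for design matrices and a new proof of Kelly's theorem, Forum Math. Sigma 2 (2014), e4.

\bibitem{HL} D. Huybrechts, M. Lehn, The Geometry of Moduli Spaces of Sheaves, second edition, Cambridge University Press, 2010.

\bibitem{L} A. Libgober, On combinatorial invariance of the cohomology of the Milnor fiber of arrangements and the Catalan equation over function fields, Adv. Stud. Pure Math. 62 (2012), 175--187.

\bibitem{MP} A. M\u acinic, S. Papadima, On the monodromy action on Milnor fibers of graphic arrangements, Topology Appl. 156 (2009), 761--774.

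\bibitem{MPP} A. M\u acinic, S. Papadima, C. R. Popescu, Modular equalities for complex reflection arrangements, Doc. Math. 22 (2017), 135--150.

\bibitem{PS1} S. Papadima, A. Suciu, The spectral sequence of an equivariant chain complex and homology with local coefficients, Trans. Amer. Math. Soc. 362 (2010), 2685--2721.

\bibitem{PS2} S. Papadima, A. Suciu, The Milnor fibration of a hyperplane arrangement: from modular resonance to algebraic monodromy, Proc. Lond. Math. Soc. 114 (2017), 961--1004.

\bibitem{P} J. V. Pereira, Vector fields, invariant varieties and linear systems, Ann. Inst. Fourier 51 (2001), 1385--1405.

\bibitem{PY} J. V. Pereira, S. Yuzvinsky, Completely reducible hypersurfaces in a pencil, Adv. Math. 219 (2008), 672--688.

\bibitem{R} I. Reider, Vector bundles of rank 2 and linear systems on algebraic surfaces, Ann. of Math. 127 (1988), 309--316.

\bibitem{XYZ} B. Xie, C. Yu, Z. Zheng, Monodromy eigenvalues of Milnor fibers for line arrangements, arXiv:2609.06416.

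\bibitem{Yo} M. Yoshinaga, Double coverings of arrangement complements and 2-torsion in Milnor fiber homology, Eur. J. Math. 6 (2020), 1097--1109.

\bibitem{Yu} S. Yuzvinsky, A new bound on the number of special fibers in a pencil of curves, Proc. Amer. Math. Soc. 137 (2009), 1641--1648.

\end{thebibliography}

\end{document}
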